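\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\LL}{{\mathcal L}}
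\newcommand{\OO}{{\mathcal O}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Comparison, Purity and Duality\\ on the Fargues--Fontaine Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove Fargues' conjecture that a constructible \'etale sheaf on the Fargues--Fontaine curve has the same cohomology as its analytification, the open case being that of $p$-torsion. We also show that finite \'etale covers extend across punctures of the adic curve, and so answer questions of Bartling on purity and on the algebraicity of Zariski-constructible sheaves. As applications we prove Poincar\'e duality on open subsets of the curve, and we show that its function field has a free absolute Galois group.
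\end{abstract}

\section{Introduction}

This paper compares the \'etale sheaves on the two forms of the Fargues--Fontaine curve, the scheme $X$ and the adic space $\X$, attached to a $p$-adic field $E$ and a complete algebraically closed field $F$ of characteristic $p$. We show that the constructible sheaves on $X$ are the same as the Zariski-constructible sheaves on $\X$, and that their cohomology is the same on both sides, with no restriction on the torsion.

For curves of finite type over a non-archimedean field of characteristic zero, results of this kind come from the comparison theorems of Berkovich \cite{Ber93} and Huber \cite{Hub} and from L\"utkebohmert's form of Riemann's Existence Theorem (\cite{Lut}; see also \cite{Ram}). These do not apply to $X$, which is not of finite type over a field. Fargues \cite{Far} identified the cohomology of local systems on $X$ in degrees at most two with the Galois cohomology of $E$. He conjectured that every constructible sheaf on $X$ has no cohomology in higher degrees (Conjecture~3.9 there), and has the same cohomology on $X$ as on $\X$ (Conjecture~3.11). Bartling \cite{Bar} proved both conjectures for torsion prime to $p$. For $p$-torsion he obtained the vanishing on the adic side, subject to an unproved hypothesis on the geometry of $\X$. He also asked whether every Zariski-constructible sheaf on $\X$ is algebraic, suggesting an analog of L\"utkebohmert's theorem as a way to decide this, and he raised the problem of purity with $p$-torsion coefficients.

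We prove the two conjectures and answer both questions affirmatively. Two local statements are needed. The first is that the completed residue fields of $\X$ have cohomological dimension at most one, even at $p$. We obtain this by combining Tsen's theorem with a device from the theory of $(\varphi,\Gamma)$-modules (\cite{CC}, \cite{Her}). The second is a form of Birkhoff factorization on annuli in $\X$. It shows that covers of a given degree can be described by equations of bounded size, so that one can pass to limits of covers. Shrinking the annuli towards a point then gives the extension theorem, while varying $F$ gives the finiteness and divisibility statements needed for duality.

Section~\ref{setup} fixes notation, and Section~\ref{prelim} contains the factorization lemma. The two conjectures are proven in Section~\ref{global} (Theorem~\ref{comparison}). Punctured discs are the subject of Section~\ref{local}; the main results there are the extension theorem (Theorem~\ref{extension}) and the resulting theorem on purity and algebraicity (Theorem~\ref{gaga}). In Section~\ref{vary} we let the field $F$ vary. (This section is used only for the applications.) Section~\ref{applications} contains Poincar\'e duality (Theorem~\ref{duality}) and the result on the absolute Galois group (Theorem~\ref{free}).

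\section{The setup for the curve and its annuli}\label{setup}

Let $E$ be a finite extension of $\Q_p$, with uniformizer $\pi$ and residue field $\FF_q$. Let $F\supset\FF_q$ be an algebraically closed field that is complete for a non-trivial absolute value, and let $\varpi\in F$ satisfy $0<|\varpi|<1$. Put
$$\bA=W(\OO_F)\otimes_{W(\FF_q)}\OO_E,\qquad \Y=\Spa\bA\smallsetminus\{\pi[\varpi]=0\},\qquad \X=\Y/\varphi^{\Z},$$
and let $X=X_F$ be the schematic curve. We use the following standard facts.

\begin{enumerate}
\item[(F1)] The scheme $X$ is connected, regular and noetherian of dimension one. Its closed points correspond to the classical points of $\X$, with the same completed local rings. Each primitive element of degree one in $\bA$ generates the ideal of a classical point of $\Y$, and each classical point is obtained from some $\pi-[a]$ with $0<|a|<1$. Its residue field $C$ is complete and algebraically closed of characteristic zero. Every element of $C$ is the value $b^\sharp$ of some $[b]$, and we normalize $|b^\sharp|=|b|$. If closed points are given degree one, then principal divisors on $X$ have degree zero. (See \cite{FF}, Chapter~2 and Theorem~6.5.2.)
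\item[(F2)] The space $\Y$ is locally strongly noetherian of dimension one. The ring of functions on a connected open affinoid is a principal ideal domain, whose maximal ideals are the classical points (\cite{Ked}; \cite{FS}, \S II.1).
\item[(F3)] (GAGA) Pullback is an equivalence between vector bundles on $X$ and on $\X$ (\cite{KL}, Theorem~8.7.7; \cite{FS}, Proposition~II.2.7).
\item[(F4)] For $E=\Q_p$, the base change of $\Y$ to the completion of $\Q_p(\mu_{p^\infty})$ is perfectoid. Its tilt is the perfection of the punctured disc $0<|T|<1$ over $F$, on which $c\in\Z_p^\times$ acts $F$-linearly by $T\mapsto(1+T)^c-1$ (\cite{SW}, \S11.2; \cite{FS}, \S II.1).
\end{enumerate}

By a {\bf cover} of $X$ we mean a finite flat morphism $f:Y\to X$ with $Y$ normal. Taking norms shows that principal divisors on $Y$ have degree zero, where again each closed point has degree one. We write $U^{\ad}$ and $\F^{\ad}$ for the analytifications of an $X$-scheme $U$ of finite type and of an \'etale sheaf $\F$, as in \cite{Bar}, \S2.1. A sheaf on $\X$ is {\bf Zariski-constructible} if it has finite stalks and is locally constant away from finitely many classical points. Cohomology is \'etale, except that $H^i(|\W|,-)$ denotes cohomology on the topological space underlying $\W$.

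\begin{notation}\label{annuli}
We consider two kinds of {\bf annuli} $\{\,|[\eps_1]|\le|t|\le|[\eps_2]|\,\}$ in $\Y$, where $\eps_1,\eps_2\in F$ and $0<|\eps_1|<|\eps_2|$.
\begin{itemize}
\item For a {\bf large} annulus, $t=\pi$ and $|\eps_2|<1$.
\item For a {\bf small} annulus, $t=\xi:=\pi-[a]$ defines a classical point $x$, and $|\eps_2|<|a|$.
\end{itemize}
We write $B$ for the ring of functions. In the second case we also consider the {\bf circles} $|\xi|=|[\eps]|$ and the {\bf discs} $|\xi|\le|[\eps]|$, for $0<|\eps|<|a|$. The discs embed in $\X$ and form a basis of neighborhoods of $x$. Since $\OO_{\X,x}$ is henselian, any given root of unity is defined on a sufficiently small disc.
\end{notation}

For a large annulus, $B$ is the completion of $\bA[1/\pi,1/[\varpi]]$ with respect to the two multiplicative norms $|\sum[b_n]\pi^n|_k=\sup_n|b_n||\eps_k|^n$, $k=1,2$. A small annulus is not a space over the residue field $C$ of $x$, but it becomes one after truncation:

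\begin{lemma}\label{truncation}
For a small annulus, or a circle (the case $\eps_1=\eps_2$), put $u=\xi/[\eps_2]$ and $v=[\eps_1]/\xi$. Then $B=B^+[1/[\eps_2]]$, where $B^+$ is the $[\eps_2]$-adic completion of $\bA[u,v]$, and
$$B^+/[\eps_2]B^+=(\OO_C/\eps_2^\sharp)[u,v]/(uv-(\eps_1/\eps_2)^\sharp).$$
\end{lemma}

\begin{proof}
Since $\pi=[a](1+[\eps_2/a]u)$, the $(\pi,[\varpi])$-adic topology of $\bA[u,v]$ is the $[\eps_2]$-adic one. So the first assertion is the definition of the ring of a rational subset. In the polynomial ring $\bA[U,V]$, the sequence $[\eps_2]$, $\xi-[\eps_2]U$, $UV-[\eps_1/\eps_2]$ is regular. Hence the quotient by the last two elements has no $[\eps_2]$-torsion, and so equals $\bA[u,v]$. Now reduce modulo $[\eps_2]$, using $\bA/\xi=\OO_C$.
\end{proof}

In this situation let $\|f\|=\inf\{|b|:f\in[b]B^+\}$, and let $\kappa$ be the residue field of $F$. By the lemma, every non-zero $f\in B$ has the form $[b]g$, where $g\in B^+$ has non-zero reduction; and then $\|f\|=|b|$. For a circle the reduction lies in $\kappa[u^{\pm1}]$, so the norm is multiplicative. For a small annulus it lies in $\kappa[u,v]/(uv)$. So the annulus is connected, and $\|\cdot\|$ is the maximum of the norms $|\cdot|_1,|\cdot|_2$ on its two boundary circles.

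Thus for both kinds of annuli, $B$ is a principal ideal domain that is complete for $\|\cdot\|=\max(|\cdot|_1,|\cdot|_2)$, with
$$|[b]|_k=|b|,\qquad |t|_k=|\eps_k|.$$
Every maximal ideal is generated by some $t-[b]$ with $|\eps_1|\le|b|\le|\eps_2|$. Indeed, we may choose $b$ so that $b^\sharp$ is the value of $t$ at the point, and $t-[b]$ is primitive of degree one. We write $K_1,K_2$ for the completions of the fraction field of $B$ at the two norms.

\section{Preliminary results}\label{prelim}

\subsection{Factorization}

A basis $e_1,\dots,e_n$ of a normed vector space is {\bf orthogonal} if the norm of $\sum b_je_j$ is always the largest of the norms of the $b_je_j$. The following lemma is a version of Birkhoff's factorization of matrices, stated in terms of bases.

\begin{lemma}\label{birkhoff}
Let $B$ be the ring of an annulus and let $M$ be a finite free $B$-module. For $k=1,2$, let $\alpha_k$ be a norm on $M\otimes_BK_k$ that has an orthogonal basis. Then $M$ has a $B$-basis that is orthogonal for both $\alpha_1$ and $\alpha_2$.
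\end{lemma}

\begin{proof}
Call a basis of $M\otimes_B\operatorname{Frac}B$ {\it good} if it is orthogonal for both norms. An orthogonal basis stays orthogonal if each vector is changed by one of smaller norm. So weak approximation gives a good basis, and after scaling it spans a lattice containing $M$. By induction on the length of the quotient, we may assume that $M$ is the kernel of a surjection $\lambda:\bigoplus Be_j\to B/\mathfrak m$, where $(e_j)$ is good and $\mathfrak m$ is maximal.

Write $\mathfrak m=(\tau-1)$, where $\tau=t/[b]$. This $\tau$ is a unit, with $|\tau|_1<|\tau|_2$. After multiplying the $e_j$ by Teichm\"uller elements, each $\lambda(e_j)$ is $0$ or $1$. Suppose that $i\ne j$, that $\lambda(e_i)=\lambda(e_j)=1$, and that for some $m\in\Z$ we have
\begin{equation}\label{dominate}
\alpha_k(\tau^me_i)\le\alpha_k(e_j)\qquad\text{for both }k=1,2.
\end{equation}
Replacing $e_j$ by $e_j-\tau^me_i$ then gives a good basis with one more vector in $M$. So we may assume that (\ref{dominate}) never occurs.

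Let $e_1,\dots,e_r$ be the vectors with $\lambda(e_j)=1$. If $r=1$, we replace $e_1$ by $(\tau-1)e_1$ and are done. Suppose $r>1$. After multiplying these vectors by powers of $\tau$ and reordering them, the ratio $\alpha_2/\alpha_1$ is non-decreasing along the sequence
$$f_1=e_1,\ \dots,\ f_r=e_r,\ f_{r+1}=\tau e_1.$$
Since (\ref{dominate}) does not occur, this forces $\alpha_1(f_{j+1})<\alpha_1(f_j)$ and $\alpha_2(f_{j+1})>\alpha_2(f_j)$. Thus $f_{j+1}-f_j$ differs from $-f_j$ by a vector of smaller $\alpha_1$-norm, and from $f_{j+1}$ by a vector of smaller $\alpha_2$-norm. Hence these $r$ differences, together with the remaining $e_j$, form a good basis. They lie in $M$, and the change of basis has determinant $\pm(\tau-1)$. So they span $M$.
\end{proof}

The next lemma uses that $B$ has characteristic zero.

\begin{lemma}\label{bounded}
Let $B$ be the ring of an annulus, and let $A$ be a generically \'etale $B$-algebra that is free of rank $N$. Let $\alpha_k$ be the spectral norm of $A\otimes_BK_k$, and put $\nu_k=\min_{1\le n\le N}|n|_k$. Then $A$ has a basis $(e_j)$ such that for $k=1,2$,
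$$\alpha_k\Bigl(\sum b_je_j\Bigr)\ge\tfrac12\max_j|b_j|_k\,\alpha_k(e_j)\qquad(b_j\in K_k).$$
The discriminant $d$ of any such basis satisfies $(\nu_k/4)^N\le|d|_k\big/\prod_j\alpha_k(e_j)^2\le1$.
\end{lemma}

\begin{proof}
Since $K_k$ is complete, there is a norm between $\alpha_k$ and $2\alpha_k$ that has an orthogonal basis. Lemma~\ref{birkhoff}, applied to these norms, gives the first assertion.

The upper bound for $d$ holds because $|\operatorname{Tr}(fg)|_k\le\alpha_k(f)\alpha_k(g)$. For the lower bound, let $f\in A\otimes_BK_k$ be non-zero. Choose a field factor on which $f$ attains its norm, and let $g$ be the inverse of $f$ on this factor and zero on the others. Then $\alpha_k(f)\alpha_k(g)=1$, and $\operatorname{Tr}(fg)$ is an integer between $1$ and $N$. So with respect to the norm $\max_j|b_j|_k\alpha_k(e_j)$ and its dual, the inverse of the trace form has operator norm at most $4/\nu_k$. Taking determinants gives the bound.
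\end{proof}

\subsection{Limits}

\begin{notation}\label{ultra}
Let $(B_i)$ be a family of non-archimedean Banach rings, and fix an ultrafilter on the index set. Limits, and the words ``almost all'', refer to this ultrafilter. Let $P$ be the ring of bounded families $(f_i)$, two of which are identified if they agree for almost all $i$. Let $\n\subset P$ be the ideal of families with $\lim\|f_i\|=0$, and put $B^*=P/\n$. If the $B_i$ are complete algebraically closed valued fields, then so is $B^*$, and we call it their {\bf ultraproduct}.
\end{notation}

\begin{lemma}\label{hensel}
For every finite $P$-algebra $R$, the pair $(R,\n R)$ is henselian. In particular, reduction is an equivalence between finite \'etale algebras over $R$ and over $R/\n R$.
\end{lemma}

\begin{proof}
The elements of $1+\n$ are units. A monic polynomial congruent to $T^m(T-1)$ modulo $\n$ has a root in $1+\n$, by Newton's method in almost all $B_i$. So $(P,\n)$ is henselian (\cite{Stacks}, Tag~09XI), and this property passes to finite algebras. The last assertion is \cite{Stacks}, Tag~09ZS.
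\end{proof}

A finitely presented $P$-algebra defines a $B_i$-algebra for almost all $i$, and similarly for morphisms. We use this without further comment.

\section{The global case}\label{global}

We first bound the cohomological dimension at each point of $\X$. We then patch, using that the topological space $|\X|$ has dimension one.

\subsection{Residue fields}

\begin{prop}\label{cdlocal}
The completed residue field $K$ at any point of $\X$ has cohomological dimension at most one.
\end{prop}

\begin{proof}
We may assume that the point has rank one. We may also assume that $E=\Q_p$, since the curve for $E$ is finite \'etale over that for $\Q_p$. The field $K$ is not formally real, so its absolute Galois group is torsion-free. By Serre's theorem \cite{Ser}, $\cd K=\cd K(\mu_{2p})$. It thus suffices to show that $H^2(L,\Z/\ell)=0$ for every prime $\ell$ and every finite extension $L$ of $K(\mu_{2p})$.

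Let $L_\infty=L(\mu_{p^\infty})$ and $\Gamma=\Gal(L_\infty/L)\subseteq1+2p\Z_p$. By (F4), the tilt of the completion of $L_\infty$ is the completed perfection of a finite separable extension $L_0$ of $\mathcal H(\eta)$, where $\mathcal H(\eta)$ is the completed residue field at a point $\eta$ of the punctured disc over $F$. The group $\Gamma$ fixes $\eta$ and acts continuously on $L_0$ by isometries. Either $L_0=F$, or $L_0$ is a completion of a finite separable extension $L_1$ of $F(T)$. So $\cd L_\infty=\cd L_0\le1$ by Tsen's theorem. This settles the case $\ell\ne p$, since $\Gamma$ is a pro-$p$ group, and also the case $\Gamma=1$.

Now let $\ell=p$, and suppose that $\Gamma$ is open in $\Z_p^\times$, with generator $\gamma$. Then $\eta$ is not an $F$-point, because $\Z_p^\times$ acts freely on those. Hence $r:=\inf_{b\in F}|T-b|$ is positive. Writing $\wp(g)=g^p-g$, the Hochschild--Serre sequence gives
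$$H^2(L,\Z/p)=H^1\bigl(\Gamma,H^1(L_0,\Z/p)\bigr)=L_0\big/\bigl(\wp(L_0)+(\gamma-1)L_0\bigr).$$
We show that this vanishes, in two steps.

\medskip
{\it Step 1:} We have $L_0=\wp(L_0)+\sum_{i=1}^{p-1}(1+T)^iL_0^p$.

\smallskip
The subgroup $\wp(L_0)$ is open, so it suffices to treat $f\in L_1$. The form
$$x_0^p-x_0x^{p-1}+\sum_{i=1}^{p-1}(1+T)^ix_i^p-fx^p$$
has degree $p$ in $p+1$ variables. By Tsen's theorem it has a non-trivial zero over $L_1$. At this zero $x\ne0$, because $1+T$ is not a $p$-th power in $L_1$. Scaling to $x=1$ gives the assertion.

\medskip
{\it Step 2:} For $0<i<p$ we have $(1+T)^iL_0^p\subseteq(\gamma-1)L_0$.

\smallskip
For large $n$ let $\gamma_n=1+p^n\in\Gamma$, so that $|\gamma_nT-T|=|T|^{p^n}$. Factoring a rational function into linear terms shows that $\gamma_n-1$ has operator norm at most $|T|^{p^n}/r$ on $F(T)$, and hence on $\mathcal H(\eta)$. Write $L_0=\mathcal H(\eta)(\theta)$, and let $Q$ be the minimal polynomial of $\theta$. Since $\gamma_n\theta\to\theta$, for large $n$ we have
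$$|Q'(\theta)|\,|\gamma_n\theta-\theta|=|Q(\gamma_n\theta)|=|(Q-\gamma_nQ)(\gamma_n\theta)|=O(|T|^{p^n}).$$
So the operator norm of $\gamma_n-1$ on $L_0$ is $O(|T|^{p^n})$.

Let $h=(1+T)^{ip^{n-1}}$. Then $|h-1|=|T|^{p^{n-1}}$. For large $n$ the operator $h\gamma_n-1=(h-1)+h(\gamma_n-1)$ is therefore bijective on $L_0$. Since
$$(\gamma_n-1)\bigl((1+T)^ig^p\bigr)=(1+T)^i(h\gamma_ng-g)^p,$$
we get $(1+T)^iL_0^p\subseteq(\gamma_n-1)L_0$. The same argument applies to any element of $1+p^n\Z_p^\times$ in place of $\gamma_n$, and in particular to a suitable power $\gamma^{p^m}$. As $(\gamma^{p^m}-1)L_0\subseteq(\gamma-1)L_0$, the proof is complete.
\end{proof}

Step 2 is the analog here of the invertibility of $\gamma-1$ on the kernel of $\psi$, as in \cite{CC} and \cite{Her}.

\subsection{Patching}

The next lemma follows the computation for rigid curves in \cite{Ber93} and \cite{dJvdP}.

\begin{lemma}\label{kummer}
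Let $\W\subseteq\X$ be open, let $\A$ be a finite locally free $\OO_\W$-algebra, and let $\mathcal Z\to\W$ be the associated finite morphism.
\begin{enumerate}
\item[(a)] Each stalk $\A_y$ is a finite product of henselian local rings whose residue fields have cohomological dimension at most one.
\item[(b)] For $n\ge1$, the Kummer sequence gives a long exact sequence
$$\cdots\to H^i(\mathcal Z,\mu_n)\to H^i(|\W|,\A^\times)\xrightarrow{\ n\ }H^i(|\W|,\A^\times)\to H^{i+1}(\mathcal Z,\mu_n)\to\cdots.$$
\item[(c)] If $\W$ is quasi-compact, then $H^i(|\W|,\A^\times)=0$ for $i\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The ring $\OO_{\X,y}$ is henselian, and its residue field has the same absolute Galois group as its completion (\cite{KL}, \S2.4). So Proposition~\ref{cdlocal} applies.

(b) Let $\tau$ be the morphism from the \'etale site of $\mathcal Z$ to $|\W|$. An affinoid has the same $\mu_n$-cohomology as the spectrum of its ring (\cite{Hub}, \S3.2). Hence the stalk of $R^i\tau_*\mu_n$ at $y$ is $H^i(\Spec\A_y,\mu_n)$. By (a) this is the kernel of $n$ on $\A_y^\times$ for $i=0$, the cokernel for $i=1$, and zero for $i\ge2$. So the natural map from the complex $\A^\times\xrightarrow{n}\A^\times$ to $R\tau_*\mu_n$ is a quasi-isomorphism.

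(c) A spectral space of dimension one has cohomological dimension at most one (\cite{Sch}; \cite{Stacks}, Tag~0A3G).
\end{proof}

We now patch local splittings of a Brauer class. (For patching of Brauer classes on curves over complete discretely valued fields, see \cite{HH}, \S7.1.)

\begin{prop}\label{brauer}
The function field of every connected cover $Y$ of $X$ has trivial Brauer group. Hence $\cd E(X)\le1$, and $H^i(V,\Gm)=0$ for all open $V\subseteq Y$ and all $i\ge2$.
\end{prop}

\begin{proof}
The closed points of $Y$ have algebraically closed residue fields. So a maximal order $\mathcal D$ in a central simple algebra over the function field is an Azumaya algebra on $Y$. Let $\A$ be the $\OO_\X$-algebra defined by $Y$. By Lemma~\ref{kummer}(a), the $\A$-algebra $\mathcal D^{\ad}$ is split locally on $|\X|$. Its splittings form a gerbe banded by $\A^\times$, which is neutral by Lemma~\ref{kummer}(c). Thus $\mathcal D^{\ad}$ is the endomorphism algebra of a locally free $\A$-module. By GAGA, $\mathcal D$ is split.

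This proves the first assertion, and hence the second. The last one then follows from the divisor sequence, exactly as for a curve over an algebraically closed field (\cite{Mil}, III.2.22).
\end{proof}

\subsection{Comparison}

\begin{thm}\label{comparison}
Let $\F$ be a constructible sheaf of abelian groups on $X$. Then the natural map
$$H^i(X,\F)\to H^i(\X,\F^{\ad})$$
is an isomorphism for all $i$, and both groups vanish for $i\ge3$.
\end{thm}

\begin{proof}
Every constructible sheaf embeds in a finite sum of skyscraper sheaves and sheaves $f_*\mu_n$, where $f:Y\to X$ is a cover on which $\mu_n$ is constant. Indeed, we may choose $Y$ so that it also trivializes the generic stalk of $\F$, and use skyscrapers at the finitely many points where $\F$ is not locally constant. So $\F$ has a right resolution by such sums, and it suffices to treat the summands (cf.\ \cite{Bar}, \S2.1).

The case of a skyscraper sheaf is clear. Finite direct images commute with analytification (\cite{Hub}, \S3.7), so it remains to compare $H^i(Y,\mu_n)$ and $H^i(Y^{\ad},\mu_n)$. Let $\A$ be the $\OO_\X$-algebra defined by $Y$. By GAGA, $H^i(Y,\Gm)=H^i(|\X|,\A^\times)$ for $i=0,1$. For $i\ge2$ both groups vanish, by Proposition~\ref{brauer} and Lemma~\ref{kummer}(c). Comparing the Kummer sequence on $Y$ with that of Lemma~\ref{kummer}(b) now gives the isomorphism.

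For the vanishing, let $g$ be the inclusion of the generic point of $X$ and let $M=g^*\F$. The sheaf $R^1g_*M$ is a sum of skyscraper sheaves, and $R^ig_*M=0$ for $i\ge2$. Since $\cd E(X)\le1$, the Leray spectral sequence gives $H^i(X,g_*M)=0$ for $i\ge3$. The kernel and cokernel of $\F\to g_*M$ are supported at closed points, so the same holds for $\F$.
\end{proof}

The last paragraph of the proof applies equally to any open subset of $X$.

\section{The local case}\label{local}

In this section $x$ is a classical point, given by $\xi=\pi-[a]$, with residue field $C$. For a disc $D$ about $x$ we write $D^*=D\smallsetminus\{x\}$. The {\bf Kummer cover} of degree $e$ of $D^*$, or of an annulus or circle in it, is the one given by $w^e=\xi$; over $D^*$ we denote it by $D_e^*$. It is connected over a circle, since $w^e-u$ is irreducible over $\kappa(u)$. Hence it is also connected over a small annulus and over $D^*$.

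\subsection{Extension of covers}

By Lemma~\ref{truncation}, annuli close to $x$ agree with annuli over $C$ to arbitrarily high precision. We use this much as in the theory of close local fields \cite{Del}, with Lemma~\ref{bounded} supplying the necessary bounds.

\begin{prop}\label{middle}
Let $T\to D^*$ be finite \'etale of degree $N$, let $e=N!$, and fix $m_0\in F$ with $|m_0|>1$. If $|\eps|$ is sufficiently small, then $T$ becomes trivial on the Kummer cover of degree $e$ of the annulus $|[\eps/m_0]|\le|\xi|\le|[\eps m_0]|$.
\end{prop}

\begin{proof}
Suppose that this fails for a sequence $\eps_i\to0$. Let $B_i$ be the rings of the corresponding annuli, and use Notation~\ref{ultra} with a non-principal ultrafilter. Put $z=\xi/[\eps_i]$, and let $C_\infty$ be the ultrapower of $C$. By Lemma~\ref{truncation}, and since $\eps_im_0\to0$, the rule $(c_i^\sharp)\mapsto([c_i])$ defines an injective ring homomorphism
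$$C_\infty[z,z^{-1}]\to B^*.$$

Choose $m_i\in F$ with $M_i:=|m_i|=|\eps_i|^{-1/(4N+1)}$. For large $i$, the longer annulus $|[m_i]|^{-1}\le|z|\le|[m_i]|$ lies in $D^*$. Apply Lemma~\ref{bounded} to $T$ over this annulus. After multiplying the basis vectors by elements $[b]z^n$, we may assume that $\alpha_1(e_j)$ and $\alpha_2(e_j)$ are within a factor of $2$ of $M_i^{-s_j}$ and $M_i^{s_j}$, for some $s_j\in[0,1)$ depending on $i$. Let $f_i$ be a coordinate of $1$ or of a product $e_je_l$, or else the discriminant or its inverse. By Lemma~\ref{bounded} there is a constant $c$, independent of $i$, such that
$$|f_i|_1\le cM_i^{-s},\qquad|f_i|_2\le cM_i^{s}$$
for some real number $s$ with $|s|\le2N$.

By Lemma~\ref{truncation}, $f_i$ differs from a finite sum $\sum_n[c_{n,i}]z^n$ by an element of norm at most
$$\|f_i\|\,|\eps_im_i|\le cM_i^{2N+1}|\eps_i|=cM_i^{-2N}.$$
The same lemma, applied to the two boundary circles, shows that $|c_{n,i}|\,|z|_k^n$ is at most the larger of $|f_i|_k$ and $cM_i^{-2N}$. Hence
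$$|c_{n,i}|\le cM_i^{-|n-s|}.$$
Now restrict to $B_i$. The coefficients $c_{n,i}$ are bounded, and the sum of the terms with $|n|>2N$ tends to zero because $M_i\to\infty$. So $(f_i)$ lies in $P$, and its class in $B^*$ lies in $C_\infty[z,z^{-1}]$.

Thus the algebras of $T$ over the $B_i$ come from a finite \'etale $P$-algebra, whose reduction modulo $\n$ is induced by a finite \'etale $C_\infty[z,z^{-1}]$-algebra of rank $N$. The field $C_\infty$ is algebraically closed of characteristic zero, so the latter algebra is split by adjoining $z^{1/e}$. By Lemma~\ref{hensel} the same holds over $P$, and hence over almost all $B_i$. Since $[\eps_i]$ is an $e$-th power, this is a contradiction.
\end{proof}

\begin{thm}\label{extension}
Every finite \'etale cover of $D^*$ becomes a disjoint union of Kummer covers after $D$ is shrunk. In particular it extends to a finite flat normal cover of $D$.
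\end{thm}

\begin{proof}
Let $e$ be as in Proposition~\ref{middle}. After shrinking, $\mu_e$ is constant on $D$, and $D^*$ is the union of a chain of annuli to which the proposition applies, with consecutive annuli meeting in circles. Their preimages in $D_e^*$ are connected, as are the preimages of the circles. So the trivializations can be matched one after another, and the cover is trivial on $D_e^*$. By Galois descent it is a disjoint union of quotients of $D_e^*$ by subgroups of $\mu_e$.
\end{proof}

So germs of finite \'etale covers of $D^*$ correspond to finite sets with an action of the inertia group $I_x=\hat\Z(1)$, just as they do on the scheme $X$.

\subsection{Purity and algebraicity}

\begin{lemma}\label{puncture}
If $\mu_e$ is constant on $D$, then $H^i(D_e^*,\mu_n)=0$ for all $i\ge2$ and $n\ge1$.
\end{lemma}

\begin{proof}
Exhaust $D^*$ by annuli with rings $B_m$, and let $R_m=B_m[w]/(w^e-\xi)$. Each maximal ideal of the Dedekind domain $R_m$ is generated by an element $w-\beta$, where $\beta=\zeta[b^{1/e}]$ and $\zeta^e=1$. So $\Pic R_m=0$. Let $\A$ be the algebra defining $D_e^*$. By Lemma~\ref{kummer}(c) and the $\varprojlim^1$ sequence, $H^i(|D^*|,\A^\times)=0$ for $i\ge2$. By Lemma~\ref{kummer}(b), it remains to show that every line bundle on $D_e^*$ is trivial.

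The maps $R_{m+1}\to R_m$ are injective with dense image. So by the Mittag-Leffler argument, a line bundle has a global section that is non-zero on each annulus. Its zeros, repeated according to multiplicity, are given by elements $w-\beta_j$, where the sequence $(\beta_j)$ is finite or tends to zero. The product $\prod_j(1-\beta_j/w)$ converges in each $R_m$ and has the same divisor as the section. The quotient of the two trivializes the bundle.
\end{proof}

\begin{thm}\label{gaga}
Let $j:U\to X$ be the inclusion of a non-empty open subset.
\begin{enumerate}
\item[(a)] Analytification is an equivalence between the finite \'etale covers of $U$ and those of $U^{\ad}$.
\item[(b)] For every constructible sheaf $\F$ on $U$ we have $(Rj_*\F)^{\ad}=Rj^{\ad}_*\F^{\ad}$, and $H^i(U,\F)=H^i(U^{\ad},\F^{\ad})$ for all $i$. In particular purity holds on $\X$: at a point outside $U^{\ad}$, the stalk of $R^ij^{\ad}_*\mu_n$ is $\mu_n$ for $i=0$, is $\Z/n$ for $i=1$, and is zero for $i\ge2$.
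\item[(c)] The functor $\F\mapsto\F^{\ad}$ is an equivalence between constructible sheaves on $X$ and Zariski-constructible sheaves on $\X$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) By Theorem~\ref{extension}, finite \'etale covers of $U^{\ad}$ and the morphisms between them extend to finite flat normal covers of $\X$. These are algebraic by GAGA. The resulting covers of $X$ are normal, and \'etale over $U$, because both properties can be checked on completed local rings.

(b) Let $x\notin U$. Choose $e$ so that the subgroup $I'$ of index $e$ in $I_x$ acts trivially on the generic stalk $M$ of $\F$. The natural map
$$H^i(I',M)\to\varinjlim_D H^i(D_e^*,M)$$
is bijective for $i\le1$ by Theorem~\ref{extension}. For $i\ge2$ both sides vanish, the right one by Lemma~\ref{puncture}. The Hochschild--Serre sequences for the group $I_x/I'=\mu_e$ now show that $H^i(I_x,M)=\varinjlim H^i(D^*,\F^{\ad})$. These are the stalks at $x$ of the two direct images, so the first assertion follows. The second is then Theorem~\ref{comparison}, applied to the sheaves $R^ij_*\F$.

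(c) On either side, giving a sheaf with finite stalks that is locally constant over $U$ amounts to giving a local system $\LL$ there and, for each $x\notin U$, a finite abelian group with a map to $(j_*\LL)_x$. By (a) and (b) these data are the same on the two sides. Now let $U$ vary.
\end{proof}

\begin{remark}\label{block}
Covers of $X$ can be modified by patching on a disc. Let $D$ be the disc $|\xi|\le|[\eps]|$, small enough that $\mu_n$ is constant on it, and let $b\in F^\times$ with $|b/\eps|$ small. The normalization of $w^n=1-[b]/\xi$ is a cyclic cover of $D$, which we call a {\bf block}. It is totally ramified at the two points $\xi=0$ and $\xi=[b]$, and \'etale elsewhere. By the binomial series it is trivial on the boundary circle. Now $D$ and the complement of $\{|\xi|<|[\eps]|\}$ form an open covering of $\X$, and they meet in this circle. So if a cover is trivial over $D$, we may replace any $n$ of its sheets there by a block. The result is a cover of $X$, by GAGA.
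\end{remark}

\section{Allowing the field to vary}\label{vary}

For a curve over an algebraically closed field, the Jacobian shows that $\Pic^0$ is divisible and has finite $n$-torsion. We prove the corresponding statements for covers of $X$ by passing to limits in the field $F$.

\begin{hypothesis}\label{family}
We are given the following.
\begin{itemize}
\item A family of complete algebraically closed extensions $F_i$ of $F$ and an ultrafilter on the index set, with ultraproduct $F_\infty$. We write $X_i$ and $X_\infty$ for the corresponding curves.
\item For $j=1,\dots,r$, elements $a_{j,i}\in F_i$ with $0<\lim|a_{j,i}|<1$, having limit $a_{j,\infty}\in F_\infty$. We assume that the $r$ points defined by the $\pi-[a_{j,i}]$ are distinct on $X_i$, for almost all $i$ and for $i=\infty$. We write $S_i$ for this set of points.
\item An integer $e\ge1$. We write $\Cov(X_i,S_i)$ for the category of covers of $X_i$ that are \'etale outside $S_i$ and whose ramification indices divide $e$.
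\end{itemize}
\end{hypothesis}

For categories of covers $\mathcal C_i$, we write $\prod'\mathcal C_i$ for the category of families of objects of bounded degree, in which objects and morphisms are considered only for almost all $i$.

\subsection{Limits on an annulus}

For a compact interval $J\subset(0,1)$ with distinct endpoints in $|F^\times|$, let $B_i(J)$ be the ring of the large annulus with these radii over $F_i$. Let $P(J)$ and $B^*(J)$ be as in Notation~\ref{ultra}. We write $J\Subset J'$ if $J$ lies in the interior of $J'$.

\begin{lemma}\label{montel}
There is a natural embedding $B_\infty(J)\to B^*(J)$ that preserves both boundary norms and is compatible with restriction and with $\varphi$. If $J\Subset J'$, then restriction maps $B^*(J')$ into $B_\infty(J)$.
\end{lemma}

\begin{proof}
The surjection $\prod\OO_{F_i}\to\OO_{F_\infty}$ induces a surjection $\prod\bA_i\to\bA_\infty$. The Gauss norms of the image of $(f_i)$ are the limits of those of the $f_i$, since the tails of the expansions $\sum[b_n]\pi^n$ are uniformly small. So $\bA_\infty$ embeds in $B^*(J)$, and we may localize and complete.

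Now let $(f_i)$ be bounded on $J'$. Up to an element of $\n$, we may assume that $f_i=\sum_{n\gg-\infty}[b_{n,i}]\pi^n$. For fixed $n$ the coefficients $b_{n,i}$ are bounded. On $J$, the terms with $|n|>m$ have norm at most $c\theta^m$, where $c$ and $\theta<1$ do not depend on $i$. So the class of $(f_i)$ is a limit of elements of the complete ring $B_\infty(J)$.
\end{proof}

To handle ramification, let $B$ be any $\Q$-algebra and let $\Delta\in B$. Put
$$R=B[\zeta,w]/(\Phi_e(\zeta),\,w^e-\Delta),$$
where $\Phi_e$ is the cyclotomic polynomial. The group $G_e=\Z/e\rtimes(\Z/e)^\times$ acts on $R$. Let $\Cov(B,\Delta)$ be the category of $G_e$-equivariant finite \'etale $R$-algebras. If $\Delta$ is a unit, this is the category of finite \'etale $B$-algebras. If $B$ is a principal ideal domain and $\Delta$ is squarefree, then by Abhyankar's Lemma it is the category of finite flat normal $B$-algebras that are \'etale away from $\Delta$, with ramification indices dividing $e$.

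We take $\Delta=\prod_j(\pi-[a_{j,i}])$. By Lemmas~\ref{montel} and~\ref{hensel} we obtain a functor
$$\Lambda_J:\Cov(B_\infty(J),\Delta)\to\Cov(B^*(J),\Delta)\simeq\Cov(P(J),\Delta)\to{\prod}'\Cov(B_i(J),\Delta),$$
which is compatible with restriction. It is faithful, because $B_\infty(J)\to B^*(J)$ is injective and an element of $P(J)$ is determined by almost all of its components.

\begin{prop}\label{limitannulus}
Let $J\Subset J'$.
\begin{enumerate}
\item[(a)] The restriction to $J$ of any object of $\prod'\Cov(B_i(J'),\Delta)$ is isomorphic to one in the image of $\Lambda_J$.
\item[(b)] The restriction to $J$ of any morphism $\Lambda_{J'}A\to\Lambda_{J'}A'$ is in the image of $\Lambda_J$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $(A_i)$ be the family, which we may assume to have constant rank $d$ over $R_i$. Choose bases over $B_i(J')$ as in Lemma~\ref{bounded}. After multiplying by elements $[b]\pi^n$, the numbers $\alpha_k(e_j)$ lie between $1$ and a positive constant that depends only on $J'$. The elements $1$, $\zeta$, $w$, $e_je_l$ and $\sigma e_j$, for $\sigma\in G_e$, then have bounded spectral norms, and hence bounded coordinates. Since $A_i$ is \'etale over $R_i$, we have
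\begin{equation}\label{discs}
\disc(A_i/B_i)=u_i\disc(R_i/B_i)^d
\end{equation}
for a unit $u_i$. At the two ends of $J'$, both discriminants are bounded above and away from zero; for the left side this is Lemma~\ref{bounded}. So $u_i$ and $u_i^{-1}$ are bounded.

Thus $(A_i)$ comes from an equivariant $R_P$-algebra $A_P$ that is free over $P$. By Lemma~\ref{montel}, on $J$ its reduction modulo $\n$ is induced by an equivariant $R_\infty$-algebra $A_\infty$ that is free over $B_\infty(J)$ and satisfies (\ref{discs}). The ring $R_\infty$ is a product of Dedekind domains, permuted transitively by $G_e$. So $A_\infty$ is projective of rank $d$ over $R_\infty$, and by (\ref{discs}) its relative discriminant is the unit ideal. Hence $A_\infty$ is \'etale over $R_\infty$.

Let $A'_P$ be the finite \'etale $R_P$-algebra lifting $A_\infty\otimes B^*$. Since $(A_P,\n A_P)$ is henselian, the given identification modulo $\n$ lifts uniquely, and so equivariantly, to a map $A'_P\to A_P$. This is a map of finite projective $P$-modules that is bijective modulo $\n$. So it is an isomorphism.

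(b) The lifts of $A$ and $A'$ to $P(J')$ are free, with bases $(e_j)$ and $(e'_l)$ lifting bases over $B_\infty(J')$. These vectors have bounded spectral norms, and hence so do the images $\psi_i(e_j)$ under the given morphism $(\psi_i)$. So the traces of the elements $\psi_i(e_j)e_l'$ are bounded. The discriminants of $(e'_l)$ are bounded away from zero at the ends of $J'$, since their limit is a non-zero element of $B_\infty(J')$. Therefore the matrices of the $\psi_i$ are bounded. By Lemma~\ref{montel} they define a morphism over $B_\infty(J)$, and by the uniqueness of lifts its image under $\Lambda_J$ is $(\psi_i)$.
\end{proof}

\subsection{Limits on the curve}

\begin{thm}\label{los}
Under Hypothesis~\ref{family}, there is an equivalence of categories
$$\Lambda:\Cov(X_\infty,S_\infty)\to{\prod}'\Cov(X_i,S_i)$$
that preserves degrees. If $\Lambda T=(T_i)$, then passing to limits identifies the points of almost all $T_i$ over $S_i$ with the points of $T$ over $S_\infty$, and this preserves ramification indices.
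\end{thm}

\begin{proof}
After applying powers of $\varphi$, the numbers $|a_{j,\infty}|$ lie in an open interval $(\rho^q,\rho)$. Let $J=[\alpha,\beta]$, with $\alpha$ slightly less than $\rho^q$ and $\beta$ slightly greater than $\rho$. The intervals $J_1=[\alpha^{1/q},\beta]$ and $J_2=[\alpha,\beta^q]$ are then disjoint, and contain none of the $|a_{j,\infty}|$. The adic curve is obtained from the annulus with radii in $J$ by identifying the parts over $J_1$ and $J_2$ by means of $\varphi$. So by GAGA, an object of $\Cov(X_i,S_i)$ is the same as an object $A$ of $\Cov(B_i(J),\Delta)$ together with an isomorphism $\varphi^*(A|_{J_1})\to A|_{J_2}$ of finite \'etale algebras. Applying the functors $\Lambda_J$ and $\Lambda_{J_2}$ to these data defines a faithful functor $\Lambda$, which does not change when $J$ is shrunk.

Choose such intervals $J\Subset J'\Subset J''$. Given a family of covers, Proposition~\ref{limitannulus}(a) shows that on $J'$ it comes from an algebra over $B_\infty(J')$. By part (b), the gluing isomorphisms and their inverses come from morphisms over $B_\infty(J_2)$. So $\Lambda$ is essentially surjective. Similarly, part (b) shows that a morphism $\Lambda T\to\Lambda T'$ comes from a morphism over $B_\infty(J)$, which respects the gluing because $\Lambda_{J_2}$ is faithful. So $\Lambda$ is full.

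Finally, $P(J)/(\pi-[a_{j,i}])$ is the ring of bounded families in the residue fields of the $j$-th points. This is a valuation ring with algebraically closed fraction field. So the finite \'etale algebra $A_P/(w,\pi-[a_{j,i}])$ over it is split, and its $G_e$-set of geometric points is the same at $\infty$ as at almost all $i$. The orbits are the points of the cover, and the stabilizers determine the ramification indices.
\end{proof}

\begin{remark}\label{descent}
By construction, $\Lambda$ is compatible with base change along a family of extensions $F_i\to F_i'$, and it sends the base change of a cover $Y$ of $X_F$ to the family of base changes of $Y$.

Every complete algebraically closed extension $F'$ of $F$ embeds isometrically over $F$ in an ultrapower of $F$, by the model completeness of algebraically closed valued fields. Applying Theorem~\ref{los} to the constant family $F_i=F$ therefore gives two descent statements. Covers of $X_F$ that become isomorphic over $F'$ are isomorphic. And if $Y_{F'}$ has a cyclic cover of prime degree $\ell$ that is branched exactly at given points of $Y$, then so does $Y$.
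\end{remark}

\subsection{Finiteness and divisibility}

In each of the next two proofs, Theorem~\ref{los} shows that a certain subset of a connected space is open and closed. Recall that $\Sigma$ is open and closed provided that, for every ultrafilter converging to a point $z$, we have $z\in\Sigma$ if and only if $\Sigma$ belongs to the ultrafilter.

\begin{prop}\label{finite}
For every non-empty open $U\subseteq X$ and every finite locally constant sheaf $\LL$ on $U$, the group $H^1(U,\LL)$ is finite.
\end{prop}

\begin{proof}
It suffices to show that $U$ has only finitely many finite \'etale covers of each degree $d$. Suppose that $T_1,T_2,\dots$ are pairwise non-isomorphic such covers, normalized over $X$, and take $e=d!$. Let $F'$ be the ultrapower of $F$ for a non-principal ultrafilter, and let $T'$ be the cover of $X_{F'}$ with $\Lambda T'=(T_i)$.

We claim that $\sigma^*T'\simeq\tau^*T'$ for any two isometric $F$-embeddings $\sigma,\tau$ of $F'$ in a complete algebraically closed field. Such a pair defines a point of the Berkovich spectrum $\mathcal M$ of $F'\hat\otimes_FF'$. By Remark~\ref{descent}, whether the claim holds depends only on this point. Let $\Sigma\subseteq\mathcal M$ be the set of points where it holds; this contains the point given by $\sigma=\tau$. Choose a pair of embeddings for each point. Given an ultrafilter on $\mathcal M$ with limit $z$, the ultraproduct of these pairs represents $z$. So $\Sigma$ is open and closed, by Theorem~\ref{los}. Since $F$ is algebraically closed, the tensor product norm is multiplicative (\cite{Poi}, \cite{BY}). Hence $F'\hat\otimes_FF'$ is a domain, and $\mathcal M$ is connected (\cite{Ber90}, \S7.4). This proves the claim.

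Let $\Omega$ be the ultrapower of $F'$ for the original ultrafilter. Let $\sigma:F'\to\Omega$ be the diagonal embedding, and let $\tau$ be the ultrapower of the inclusion $F\to F'$. Then $\Lambda\sigma^*T'$ is the constant family $T'$, while $\Lambda\tau^*T'$ is the family $((T_i)_{F'})$. By the claim, $(T_i)_{F'}\simeq T'$ for almost all $i$. So two of the $T_i$ are isomorphic by Remark~\ref{descent}, a contradiction.
\end{proof}

\begin{prop}\label{divisible}
For every connected cover $f:Y\to X$, the group $\Pic^0Y$ is divisible. Hence the degree gives an isomorphism $H^2(Y,\mu_n)=\Z/n$.
\end{prop}

\begin{proof}
Fix a prime $\ell$. After passing to a cover of degree prime to $\ell$ and taking norms, we may assume that $\mu_\ell$ is constant on $Y$. Choose $y_0\in Y$ lying over a point that is not a branch point. Let $S$ consist of $f(y_0)$ and the branch points, and put $V=f^{-1}(X\smallsetminus S)$. Let $\mathcal V$ be the set of rank one points of $V^{\ad}$, with its Berkovich topology. It is connected, by Theorem~\ref{gaga}(a).

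For $z\in\mathcal V$, choose a complete algebraically closed field $C_z$ containing the residue field at $z$, and lift $f(z)$ to $\Y$. The tilt $F_z$ of $C_z$ is then an extension of $F$, and we obtain a closed point $y_z$ of $Y_{F_z}$ with residue field $C_z$, not lying over $S$. Let $\Sigma$ be the set of $z$ for which $Y_{F_z}$ has a cyclic cover of degree $\ell$ that is branched exactly at $y_0$ and $y_z$. By Remark~\ref{descent} this does not depend on the choices.

Consider an ultrafilter on $\mathcal V$ with limit $z$, and lift the points near $z$ to $\Y$ by a local section. The fields $F_{z'}$ and the sets $S\cup\{f(y_{z'})\}$ satisfy Hypothesis~\ref{family}, with $e=\ell\cdot(\deg f)!$, and the limit of the points $y_{z'}$ lies over $z$. So $\Sigma$ is open and closed, by Theorem~\ref{los}. It is non-empty, since we can insert a block into the trivial $\Z/\ell$-cover of $Y$ on a disc about $y_0$ (Remark~\ref{block}). Hence $\Sigma=\mathcal V$.

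In particular, for every closed point $y\in V$, Kummer theory gives a rational function on $Y$ whose divisor is congruent to $ay+by_0$ modulo $\ell$, with $a,b$ prime to $\ell$. Since the divisor has degree zero, $a\equiv-b$, and so $y-y_0\in\ell\Pic Y$. The points of $V$ generate $\Pic Y$, by weak approximation. So $\Pic^0Y$ is $\ell$-divisible. The last assertion follows because $H^2(Y,\mu_n)=\Pic Y/n$, by Proposition~\ref{brauer}.
\end{proof}

\section{Applications}\label{applications}

\subsection{Poincar\'e duality}

Fargues interpreted Tate's local duality for $E$ as Poincar\'e duality for local systems on the whole of $X$ (\cite{Far}, Corollary~3.8). We can now allow ramification. For an open subset $j:U\to X$ we put $H^i_c(U,\LL)=H^i(X,j_!\LL)$.

\begin{thm}\label{duality}
Let $U\subseteq X$ be non-empty and open, let $\LL$ be a finite locally constant sheaf of $\Z/n$-modules on $U$, and let $\LL'=\mathcal{H}om(\LL,\mu_n)$. Then for every $i$, the cup product
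$$H^i(U,\LL)\times H_c^{2-i}(U,\LL')\to H^2_c(U,\mu_n)=\Z/n$$
is a perfect pairing of finite groups.
\end{thm}

\begin{proof}
We use the classical d\'evissage for curves (cf.\ \cite{Mil}, V.2.1). By filtering $\LL$ we may assume that $n=\ell$ is prime. The pairing defines a morphism of $\delta$-functors
$$d^i(\LL):H^i(U,\LL)\to H^{2-i}_c(U,\LL')^\vee,$$
and both sides vanish unless $0\le i\le2$. Call a sheaf {\it induced} if it is a finite sum of sheaves $f_*\Z/\ell$, where $f:V\to U$ is a connected finite \'etale cover on which $\mu_\ell$ is constant. Since norms preserve degrees of divisors, $d^i(f_*\Z/\ell)$ is the corresponding map for the constant sheaf on $V$.

Let $Y\supseteq V$ be the associated cover of $X$, and let $s$ be the number of points of $Y\smallsetminus V$. By Proposition~\ref{divisible}, $H^2_c(V,\mu_\ell)=\Z/\ell$, and $H^2(V,\mu_\ell)=\Pic V/\ell$ vanishes if $s>0$. So $d^0$ and $d^2$ are bijective on induced sheaves. The localization sequences show that $H^1(V,\Z/\ell)$ and $H^1_c(V,\mu_\ell)$ both have dimension $\dim H^1(Y,\Z/\ell)+\max(s-1,0)$, which is finite by Proposition~\ref{finite}.

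Every $\LL$ fits in an exact sequence $0\to\LL\to\I\to\mathcal Q\to0$ with $\I$ induced. We compare the two long exact sequences. First, $d^0$ is injective for all sheaves, and applying this to $\mathcal Q$ shows that it is bijective for all sheaves. Next, since $H^1(U,\LL)$ is finite, we can choose $\I$ so that $H^1(U,\LL)\to H^1(U,\I)$ is zero. It follows that $d^1$ is always injective. By the count of dimensions it is bijective on induced sheaves, and then on all sheaves by the five lemma. Finally, $d^2$ is injective for all sheaves because it is so for $\I$; and applying this to $\mathcal Q$ shows that it is bijective. The groups in degrees zero and one are finite, and hence so are all the others.
\end{proof}

By Theorems~\ref{comparison} and~\ref{gaga}, the same duality holds for every finite local system on $U^{\ad}$, where $H^i_c$ denotes the cohomology of the extension by zero to $\X$. It also follows by excision that every Zariski-constructible sheaf on $\X$ has finite cohomology.

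\subsection{The absolute Galois group}

The function field of a curve over an algebraically closed field has a free absolute Galois group, by theorems of Harbater \cite{Har} and Pop \cite{Pop}. Their strategy of adding branch points by patching can be used here, with the blocks of Remark~\ref{block}.

\begin{thm}\label{free}
The absolute Galois group $\mathcal G$ of $E(X)$ is a free profinite group, whose rank is the cardinality $m$ of $X$.
\end{thm}

\begin{proof}
The cardinal $m$ is infinite, and $\mathcal G$ has at most $m$ open subgroups by the proof of Proposition~\ref{finite}. By the criterion of Melnikov and Chatzidakis (\cite{FJ}, \S25.1), it suffices to prove the following. Let $G$ be a finite group, let $N\ne1$ be a normal subgroup, and let $\mathcal G\to G/N$ be a surjection. Then there are $m$ surjections $\mathcal G\to G$ that lift it.

The group $\mathcal G$ is projective by Proposition~\ref{brauer}, so there is some lift. It defines a possibly disconnected $G$-Galois cover $T$ of $X$. For each $g\ne1$ in $N$ choose a small disc on which $T$ is trivial, with these discs disjoint. Over the disc for $g$, replace $T$ by the cover induced from a block with group $\langle g\rangle$. This does not change $T/N$. So we get a new lift $\mathcal G\to G$, whose image $G'$ contains a conjugate of every element of $N$.

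Since $G=G'N$, each $G$-conjugate of $G'\cap N$ is an $N$-conjugate. Thus $N$ is the union of the conjugates of its subgroup $G'\cap N$, which forces $G'\cap N=N$. Hence $G'=G$. The new cover can be made to ramify over any given point outside the branch locus of $T$, and each cover has only finitely many branch points. So we obtain $m$ distinct surjections.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} S.~Bartling. Sur la cohomologie \'etale de la courbe de Fargues--Fontaine. arXiv:2206.14253.

\bibitem{BY} I.~Ben Yaacov. Tensor products of valued fields. Bull.\ Lond.\ Math.\ Soc.\ {\bf 47} (2015).

\bibitem{Ber90} V.~Berkovich. {\it Spectral Theory and Analytic Geometry over Non-Archimedean Fields}. Amer.\ Math.\ Soc., 1990.

\bibitem{Ber93} V.~Berkovich. \'Etale cohomology for non-Archimedean analytic spaces. Publ.\ Math.\ IH\'ES {\bf 78} (1993).

\bibitem{CC} F.~Cherbonnier, P.~Colmez. Repr\'esentations $p$-adiques surconvergentes. Invent.\ Math.\ {\bf 133} (1998).

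\bibitem{Del} P.~Deligne. Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$. In: {\it Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984.

\bibitem{Far} L.~Fargues. $G$-torseurs en th\'eorie de Hodge $p$-adique. Compos.\ Math.\ {\bf 156} (2020).

\bibitem{FF} L.~Fargues, J.-M.~Fontaine. Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique. Ast\'erisque {\bf 406} (2018).

\bibitem{FS} L.~Fargues, P.~Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem{FJ} M.~Fried, M.~Jarden. {\it Field Arithmetic}, third edition. Springer, 2008.

\bibitem{Har} D.~Harbater. Fundamental groups and embedding problems in characteristic $p$. Contemp.\ Math.\ {\bf 186} (1995).

\bibitem{HH} D.~Harbater, J.~Hartmann. Patching over fields. Israel J.\ Math.\ {\bf 176} (2010).

\bibitem{Her} L.~Herr. Sur la cohomologie galoisienne des corps $p$-adiques. Bull.\ Soc.\ Math.\ France {\bf 126} (1998).

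\bibitem{Hub} R.~Huber. {\it \'Etale Cohomology of Rigid Analytic Varieties and Adic Spaces}. Vieweg, 1996.

\bibitem{dJvdP} J.~de Jong, M.~van der Put. \'Etale cohomology of rigid analytic spaces. Doc.\ Math.\ {\bf 1} (1996).

\bibitem{Ked} K.~Kedlaya. Noetherian properties of Fargues--Fontaine curves. Int.\ Math.\ Res.\ Not.\ (2016); arXiv:1410.5160.

\bibitem{KL} K.~Kedlaya, R.~Liu. Relative $p$-adic Hodge theory: foundations. Ast\'erisque {\bf 371} (2015).

\bibitem{Lut} W.~L\"utkebohmert. Riemann's existence problem for a $p$-adic field. Invent.\ Math.\ {\bf 111} (1993).

\bibitem{Mil} J.~Milne. {\it \'Etale Cohomology}. Princeton University Press, 1980.

\bibitem{Poi} J.~Poineau. Les espaces de Berkovich sont ang\'eliques. Bull.\ Soc.\ Math.\ France {\bf 141} (2013).

\bibitem{Pop} F.~Pop. \'Etale Galois covers of affine smooth curves. Invent.\ Math.\ {\bf 120} (1995).

\bibitem{Ram} L.~Ramero. Local monodromy in non-archimedean analytic geometry. Publ.\ Math.\ IH\'ES {\bf 102} (2005).

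\bibitem{Sch} C.~Scheiderer. Quasi-augmented simplicial spaces, with an application to cohomological dimension. J.\ Pure Appl.\ Algebra {\bf 81} (1992).

\bibitem{SW} P.~Scholze, J.~Weinstein. {\it Berkeley Lectures on $p$-adic Geometry}. Princeton University Press, 2020.

\bibitem{Ser} J.-P.~Serre. Sur la dimension cohomologique des groupes profinis. Topology {\bf 3} (1965).

\bibitem{Stacks} The Stacks Project. {\tt https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
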